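\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fE}{\mathfrak{E}}

\title{BSDEs and nonlinear expectations at a singular horizon\\ in general spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study scalar backward stochastic differential equations in a general filtered probability space, for the drivers that generate translation invariant nonlinear expectations. The integrator and the Lipschitz bound are random, and the integrated Lipschitz bound may be infinite at the horizon. No discounting, ergodicity or convexity is assumed. We prove existence, uniqueness and comparison, in the sense of Perron's method, for every bounded measurable terminal value. The proof uses Borel determinacy. As a consequence, zero-sum stochastic differential games on an infinite horizon, and finite-action stochastic games on arbitrary state spaces, have a value for every bounded measurable payoff. We also deduce that every Borel subset of the boundary of a bounded regular domain is resolutive for the $p$-Laplace equation, and that $p$-harmonic measure is inner regular on Borel sets.
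\end{abstract}

\section{Introduction}

A backward stochastic differential equation (BSDE) prescribes the dynamics and the final value of an adapted process. The equations which generate translation invariant nonlinear expectations have the form
\begin{equation}\label{eq:intro}
dY_t=-F(\omega,t,Z_t)\,d\mu_t+\sum_i Z^i_t\,dM^i_t,\qquad Y_T=Q,
\end{equation}
where $Y$ is scalar and $F(\omega,t,0)=0$. Cohen and Elliott \cite{CE} solved such equations in any separable filtered space, for a finite deterministic measure $\mu$ and a uniformly Lipschitz driver $F$. They showed that, when comparison holds, $Q\mapsto Y_t$ is a time-consistent nonlinear expectation; a converse is given in \cite{Cohen}. In \cite[Remark 6.3]{CE} they identify a random Lipschitz bound and a predictable integrator as the natural limit of the theory.

If $c_t$ is the square of the Lipschitz bound, the relevant quantity is the clock $C=\int c\,d\mu$. The existing results ask that $C$ should not grow too much. It is bounded in \cite{CW}, it satisfies a BMO condition in \cite{BC}, and it enters exponential weights imposed on the data in \cite{EH,PPS,PR}. These conditions exclude even a constant Lipschitz bound on an infinite horizon with a general bounded terminal value. That case is usually approached through discounting \cite{BH} or ergodicity \cite{FHT}, and the terminal value then disappears from the problem.

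There is a reason for this restriction. When $C_T=\infty$, the measures obtained by linearizing the driver can be mutually singular, so the behavior of $Q$ on null sets matters. For convex $F$ one can still take a supremum of linear expectations, and duality of this kind underlies the extensions of nonlinear expectations to measurable claims in \cite{DKN,NvH}. Without convexity there is no such formula. Nor can one use a monotone class argument, since the map $Q\mapsto Y_0$ need not be continuous along monotone sequences.

In this paper we show that the problem is nevertheless well posed. For every bounded measurable $Q$ we prove (Theorem \ref{thm:main}) that
\begin{equation}\label{eq:nogap}
\sup\Big\{Y_0:\limsup_{t\uparrow T}Y_t\le Q\Big\}
=\inf\Big\{Y_0:\limsup_{t\uparrow T}Y_t\ge Q\Big\}.
\end{equation}
Here $Y$ ranges over the bounded processes with the dynamics in \eqref{eq:intro}, and the inequalities are required under all the linearizing measures. Exactly one such process lies between the two families, and it tends to $Q$ wherever $C_T<\infty$. The resulting operator obeys a comparison theorem and is a nonlinear expectation.

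This has consequences whose statements do not involve BSDEs. Under Isaacs' condition, a zero-sum game in which the players control the drift of a Brownian motion is known to have a value on a finite horizon \cite{Elliott,HL}, and for long-run averages under stability assumptions \cite{BG}. We obtain a value for every bounded measurable function of the infinite path (Theorem \ref{thm:sdg}). We obtain the same for finite-action stochastic games on an arbitrary measurable state space (Theorem \ref{thm:sg}). For uncountable state spaces, Maitra and Sudderth treated general Borel payoffs in a finitely additive model \cite{MS98}, and limit superior payoffs in a countably additive one \cite{MS93}.

A further consequence concerns the Dirichlet problem for the $p$-Laplacian, which defines a nonconvex nonlinear expectation with no reference measure. In a regular domain, the upper and lower Perron solutions are known to agree for indicators of closed or open sets \cite[Chapter 9]{HKM}. As far as we know, the question for Borel sets has remained open for $p\ne2$, even in a disc. We answer it affirmatively in Theorem \ref{thm:pharm}.

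The closest earlier work is Martin's proof that Blackwell games are determined \cite{Martin98}. We take from it the idea of an auxiliary game in which one player proposes continuation values and the other selects the next state. Martin's argument concerns countable trees. In a general space a winning strategy has no measurability, and so does not define a stochastic process. Our approach differs in letting both players choose events of positive probability, in the manner of the Banach--Mazur game. Countably many positions then suffice at each stage, and measurable processes can be read off from either player's strategy.

\section{Infinite games}

Consider two players, I and II, who alternately choose elements of a fixed set, each knowing all earlier moves. Rules specify which moves are legal, and leave at least one legal move in each position. A \emph{play} is an infinite sequence of legal moves. We give the set of moves the discrete topology and the set of plays the product topology. Our construction rests on the following result; see also \cite[Theorem 20.5]{Kechris}.

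\begin{theorem}[Borel determinacy; \cite{Martin85}]\label{thm:det}
Suppose that I wins on a Borel set of plays and II wins on its complement. Then one of the players has a winning strategy.
\end{theorem}

The set of moves may have any cardinality. A strategy is simply a function from positions to legal moves.

\section{BSDEs at a singular horizon: A definition}

Let $(\Omega,\F,\PP)$ carry a right-continuous filtration $\{\F_t\}$. We fix bounded stopping times $0=T_0<T_1<\cdots$, put $T=\lim_nT_n\le\infty$, and suppose that $\F=\sigma(\bigcup_n\F_{T_n})$. Processes are defined on $[0,T[$, and ``(super)martingale'' means (super)martingale on each $[0,T_n]$. A set is \emph{locally null} if it is covered by countably many $\PP$-null sets belonging to $\bigcup_n\F_{T_n}$. Processes are identified if they agree outside such a set. We make two assumptions on the space.
\begin{enumerate}
\item[(S1)] $\F_0$ is trivial and contains the locally null sets, and $L^2(\F)$ is separable.
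\item[(S2)] For each strictly positive martingale $\Lambda$ with $\Lambda_0=1$, there is a probability measure on $\F$ with density $\Lambda_{T_n}$ on $\F_{T_n}$ for every $n$.
\end{enumerate}
These hold on the usual canonical path spaces with $T_n=n$, after the augmentation described in \cite{NN}. When the $T_n$ are exit times, (S2) is the property used to construct F\"ollmer's measure \cite{Follmer}. Note that we do not add all $\PP$-null sets to $\F_0$.

By \cite{DV} there are strongly orthogonal martingales $M^1,M^2,\dots$, square integrable on each $[0,T_n]$, such that every martingale with this integrability is a constant plus an integral $Z\cdot M=\sum_i\int Z^i\,dM^i$. We write $H^2_M$ for the predictable sequence-valued $Z$ with $E\langle Z\cdot M\rangle_{T_n}<\infty$ for all $n$, identifying those with the same integral.

Let $\mu$ be a predictable nondecreasing c\`adl\`ag process. Following \cite{CE}, put $\|z\|^2_{M_t}=\sum_i(z^i)^2\phi^i_t$, where $\phi^i$ is the density of the part of $d\langle M^i\rangle$ which is absolutely continuous with respect to $d\mu$. Then
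\begin{equation}\label{eq:iso}
\|Z_t\|^2_{M_t}\,d\mu_t\le d\langle Z\cdot M\rangle_t.
\end{equation}
Fix a predictable $c\ge0$ and a constant $\gamma\in\,]0,1]$. Put $C_t=\int_{]0,t]}c\,d\mu$ and $C_T=\lim_nC_{T_n}$. We suppose that the $T_n$ have been chosen so that, for some constant $\kappa$,
\begin{equation}\label{eq:mesh}
C_{T_{n+1}}-C_{T_n}\le\kappa\qquad\text{for all }n.
\end{equation}
If $C$ is finite before $T$ and has bounded jumps, such times are found by stopping whenever $C$ has increased by one. In particular, \eqref{eq:mesh} places no condition on $C_T$.

\begin{definition}
Let $\mathcal N$ be the set of martingales $N$ with $N_0=0$, $d\langle N\rangle\le dC$ and $\Delta N\ge\gamma-1$. The stochastic exponential $\fE(N)$ of such an $N$ is a strictly positive martingale, by \eqref{eq:L2} below. Let $\fP$ be the set of measures obtained from these exponentials by (S2). A property holds \emph{quasi-surely} (q.s.) if it holds almost surely under every member of $\fP$.
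\end{definition}

Clearly $\PP\in\fP$, and locally null sets are null under every member of $\fP$.

\begin{definition}
A predictable real function $F(\omega,t,z)$ is a \emph{balanced driver} if
\[
F(t,0)=0,\qquad |F(t,z)-F(t,z')|^2\le c_t\|z-z'\|^2_{M_t},
\]
and if for all $Z,Z'\in H^2_M$ there is an $N\in\mathcal N$ with
\begin{equation}\label{eq:bal}
\big(F(t,Z_t)-F(t,Z'_t)\big)\,d\mu_t=d\langle N,(Z-Z')\cdot M\rangle_t .
\end{equation}
\end{definition}

\begin{remark}
When all martingales are continuous, \eqref{eq:bal} follows from the Lipschitz bound, with $N$ an integral against $(Z-Z')\cdot M$. When there are jumps, it is a condition of the kind used for comparison in \cite{CE,Royer}.
\end{remark}

\begin{definition}\label{def:sol}
An \emph{$F$-martingale} is a bounded adapted c\`adl\`ag process $Y$ such that, for some $Z\in H^2_M$,
\begin{equation}\label{eq:bsde}
Y_t=Y_0-\int_{]0,t]}F(s,Z_s)\,d\mu_s+(Z\cdot M)_t,\qquad t<T.
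\end{equation}
We write $\overline Y=\limsup_{t\uparrow T}Y_t$. Let $Q$ be a bounded $\F$-measurable function. An $F$-martingale $U$ is a \emph{lower solution} if $\overline U\le Q$ q.s., and an $F$-martingale $V$ is an \emph{upper solution} if $\overline V\ge Q$ q.s. A \emph{solution of the BSDE with data $(F,Q)$} is an $F$-martingale $Y$ with $U\le Y\le V$ for all lower solutions $U$ and all upper solutions $V$.
\end{definition}

The process $Z$ is determined by $Y$, through its canonical decomposition.

\begin{remark}\label{rem:ex}
Neither of the more obvious terminal conditions gives a well-posed problem. Take a Brownian motion $W$, with $\mu_t=C_t=t$, $T_n=n$ and $F(z)=|z|$. If $\tau$ is the hitting time of $-1$, then $1-e^{-2(1+W_{t\wedge\tau})}$ is a nonzero $F$-martingale which tends to zero $\PP$-a.s. So an almost sure terminal condition does not give uniqueness.

Next let $Q=I_{\{W_t/t\to1\}}$. Every $F$-martingale is a supermartingale under the measure giving $W$ unit drift. Hence $\overline Y\ge Q$ q.s.\ forces $Y\ge1$, although $Q=0$ $\PP$-a.s. So quasi-sure equality does not give existence.
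\end{remark}

\section{Inequalities for changes of measure}

\subsection{Densities}

We first show that the members of $\fP$ are uniformly equivalent for as long as the clock stays bounded.

\begin{lemma}\label{lem:equiv}
For $a>0$ and $K<\infty$ there is a constant $b=b(a,K,\gamma)>0$ such that the following hold for all $\PP',\PP''\in\fP$.
\begin{enumerate}
\item[(i)] Let $\sigma\le\tau\le T_n$ be stopping times with $C_\tau-C_\sigma\le K$, and let $B\in\F_\tau$. Then $\PP''(B|\F_\sigma)\ge b$ on $\{\PP'(B|\F_\sigma)\ge a\}$.
\item[(ii)] If $B\in\F$, $B\subseteq\{C_T\le K\}$ and $\PP'(B)\ge a$, then $\PP''(B)\ge b$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $N\in\mathcal N$ put $L=\fE(N)_\tau/\fE(N)_\sigma$. The process $\fE(N)^2/\fE(\langle N\rangle)$ is a nonnegative local martingale, so
\begin{equation}\label{eq:L2}
E[L^2|\F_\sigma]\le e^K.
\end{equation}
Since $x-\log(1+x)\le x^2/(2\gamma^2)$ for $x\ge\gamma-1$, we have $\log L\ge N_\tau-N_\sigma-([N]_\tau-[N]_\sigma)/(2\gamma^2)$. Therefore
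\begin{equation}\label{eq:log}
E[(\log L)^-|\F_\sigma]\le k:=\sqrt K+K/(2\gamma^2).
\end{equation}
On $\{\PP'(B|\F_\sigma)\ge a\}$, the Cauchy--Schwarz inequality and \eqref{eq:L2} give $\PP(B|\F_\sigma)\ge a':=a^2e^{-K}$. By \eqref{eq:log}, the density ratio of $\PP''$ is below $e^{-2k/a'}$ with conditional probability at most $a'/2$. This proves (i) with $b=\frac12a'e^{-2k/a'}$.

For (ii), replace $N$ by $\int I_{\{C\le K\}}\,dN$. This does not change the measure of $A\cap\{C_{T_n}\le K\}$ for $A\in\F_{T_m}$ and $n\ge m$. Letting $n\to\infty$, we see that it does not change the measure on $\{C_T\le K\}$. The new exponential is bounded in $L^2$, and its limit satisfies \eqref{eq:L2} and \eqref{eq:log} with $\sigma=0$, by Fatou's lemma. The same argument now applies.
\end{proof}

\subsection{The equation before the horizon}

\begin{lemma}\label{lem:lin}
Let $F\ge F'$ be balanced drivers, $V$ an $F$-martingale and $U$ an $F'$-martingale. Then $V-U$ is a supermartingale under some $\tilde\PP\in\fP$, and a martingale if $F=F'$. It converges $\tilde\PP$-a.s.\ to $\overline V-\overline U$, and for every stopping time $\sigma\le T_n$,
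\[
V_\sigma-U_\sigma\ge E_{\tilde\PP}[\overline V-\overline U\,|\,\F_\sigma],
\]
with equality if $F=F'$.
\end{lemma}

\begin{proof}
Let $Z,Z'$ be the integrands of $V,U$. Take $N$ from \eqref{eq:bal}, and let $\tilde\PP$ be the associated measure. With $X=(Z-Z')\cdot M$,
\[
d(V-U)=dX-d\langle N,X\rangle-\big(F(t,Z'_t)-F'(t,Z'_t)\big)\,d\mu .
\]
By Girsanov's theorem \cite[Theorem III.3.11]{JS}, $X-\langle N,X\rangle$ is a local martingale under $\tilde\PP$. As $V-U$ is bounded, it is a supermartingale (a martingale if $F=F'$) and converges as $t\uparrow T$. Wherever it converges, its limit is $\overline V-\overline U$. Optional sampling and bounded convergence complete the proof.
\end{proof}

In particular, every lower solution lies below every upper solution. Taking $U=0$, we also see that each $F$-martingale is a martingale under some member of $\fP$.

The next lemma is the usual contraction argument, adapted to a random clock.

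\begin{lemma}\label{lem:finite}
Let $F$ be balanced and $X\in L^\infty(\F_{T_n})$. There is a unique $F$-martingale $Y^X$ with $Y^X_t=X$ for $t\ge T_n$.
\end{lemma}

\begin{proof}
We work on $[0,T_n]$, where $w=\fE(2C)$ is predictable, bounded and at least one. Given $Z$, put $Y_t=E[X+\int_{]t,T_n]}F(s,Z_s)\,d\mu_s|\F_t]$, and let $\hat Z$ be the integrand of its martingale part. Write $\delta$ for the difference arising from two inputs, and define $f$ by $\delta F\,d\mu=f\,dC$. By \eqref{eq:iso}, $f^2\,dC\le d\langle\delta Z\cdot M\rangle$.

Put $y=\delta Y_--f\Delta C$. By the product rule, the predictable finite variation part of $w(\delta Y)^2$ has differential
\[
w\,d\langle\delta\hat Z\cdot M\rangle+w_-\big(2y^2-2yf-f^2\Delta C\big)\,dC
\ \ge\ w\,d\langle\delta\hat Z\cdot M\rangle-\tfrac12wf^2\,dC,
\]
where we used $2y^2-2yf\ge-f^2/2$ and $w=w_-(1+2\Delta C)$. The local martingale part is a martingale, since $\sup|\delta Y|\in L^2$. As $\delta Y_{T_n}=0$, we obtain
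\[
E\int w\,d\langle\delta\hat Z\cdot M\rangle\le\tfrac12E\int w\,d\langle\delta Z\cdot M\rangle .
\]
The map $Z\mapsto\hat Z$ thus has a fixed point, which we extend by zero after $T_n$.

The associated $Y$ satisfies \eqref{eq:bsde}. As in Lemma \ref{lem:lin}, it is a local martingale under some $\tilde\PP\in\fP$, and $\sup|Y|$ is $\tilde\PP$-integrable by \eqref{eq:L2}. Hence $Y$ is a $\tilde\PP$-martingale, and is bounded. Uniqueness follows from Lemma \ref{lem:lin}.
\end{proof}

We can now show that the terminal behavior of an $F$-martingale is visible along the sequence $T_n$.

\begin{lemma}\label{lem:sample}
If $F$ is balanced and $U$ is an $F$-martingale, then $\overline U=\limsup_nU_{T_n}$ q.s.
\end{lemma}

\begin{proof}
Let $|U|\le m$, with $m>0$, and let $U$ be a martingale under $\PP'\in\fP$. Fix rationals $r<s$, and put
\[
\sigma_n=\inf\{t\ge T_n:U_t>s\}\wedge T_{n+1},\qquad B_n=\{U_{T_{n+1}}>r\}\in\F_{\sigma_{n+1}}.
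\]
On $\{\sigma_n<T_{n+1}\}$, optional sampling gives $s\le r+(m+|r|)\,\PP'(B_n|\F_{\sigma_n})$. Let $\PP''\in\fP$. By \eqref{eq:mesh} and Lemma \ref{lem:equiv}(i), $\PP''(B_n|\F_{\sigma_n})\ge b$ on this event, where $b>0$ does not depend on $n$.

If $\overline U>s$, then $\sigma_n<T_{n+1}$ infinitely often. By L\'evy's conditional Borel--Cantelli lemma, infinitely many $B_n$ then occur, $\PP''$-a.s. Thus $\limsup_nU_{T_n}\ge r$ q.s.\ on $\{\overline U>s\}$, and the result follows.
\end{proof}

\section{Existence of solutions: The discrete problem}

This section is independent of the assumptions made above. Let $(\Omega,\G,\PP)$ be any probability space, with $\sigma$-algebras $\G_0\subseteq\G_1\subseteq\cdots$ generating $\G$ and with $\G_0$ trivial. Locally null sets are defined in terms of the $\G_n$. We are given maps $\E_n:L^\infty(\G_{n+1})\to L^\infty(\G_n)$ which preserve constants and satisfy, for all $A\in\G_n$ and $r\in\R$,
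\begin{equation}\label{eq:E}
X\le X'+r\ \text{ a.s.\ on }A\quad\Longrightarrow\quad\E_n(X)\le\E_n(X')+r\ \text{ a.s.\ on }A.
\end{equation}

\begin{theorem}\label{thm:disc}
Let $Q:\Omega\to[0,1]$ be $\G$-measurable and let $\varepsilon>0$. There are adapted $[0,1]$-valued sequences $(\alpha_n)$ and $(\beta_n)$ such that
\[
\alpha_n\le\E_n(\alpha_{n+1}),\qquad\beta_n\ge\E_n(\beta_{n+1}),\qquad\beta_0\le\alpha_0+\varepsilon\qquad\text{a.s.},
\]
and, outside a locally null set,
\[
\limsup_n\alpha_n\le Q\le\limsup_n\beta_n .
\]
\end{theorem}

\begin{proof}
The function $Q$ is measurable with respect to countably many events of $\bigcup_n\G_n$. Listing these, with copies of $\Omega$ inserted as necessary, we find $B_n\in\G_n$ and a Borel map $f:\{0,1\}^{\mathbb N}\to[0,1]$ such that
\[
Q(\omega)=f\big(I_{B_1}(\omega),I_{B_2}(\omega),\dots\big)\qquad\text{for every }\omega.
\]

For $y\in[0,1]$ we define a game $\Gamma(y)$. Put $D_0=\Omega$ and $y_0=y$. Round $n\ge0$ is played as follows.
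\begin{itemize}
\item Player I chooses a nonnull $A_n\in\G_n$ with $A_n\subseteq D_n$, and a $\G_{n+1}$-measurable $h_n:\Omega\to[0,1]$ taking finitely many values, such that $\E_n(h_n)\ge y_n$ a.s.\ on $A_n$.
\item Player II chooses a nonnull $D_{n+1}\in\G_{n+1}$ with $D_{n+1}\subseteq A_n$, on which both $h_n$ and $I_{B_{n+1}}$ are constant. Their values there are called $y_{n+1}$ and $x_{n+1}$.
\end{itemize}
Player I wins if $\limsup_ny_n\le f(x_1,x_2,\dots)$. Legal moves always exist. Each $x_n$ and $y_n$ depends on finitely many moves, so the winning set is Borel and Theorem \ref{thm:det} applies.

\medskip\noindent\emph{Step 1: A winning strategy for I yields $(\alpha_n)$, with $\alpha_0=y$.}
We construct countable sets $\Pi_n$ of positions, consistent with the strategy and ending with I's move in round $n$. The events $A_n(\pi)$, $\pi\in\Pi_n$, will be disjoint and will cover $\Omega$ up to a null set. Let $\Pi_0$ consist of I's first move; here $\PP(A_0)=1$ because $\G_0$ is trivial.

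Given $\pi\in\Pi_n$, consider its extensions by a move of II and I's reply. By Zorn's lemma, choose a maximal family of these for which the events $A_{n+1}$ are disjoint. The events are nonnull, so the family is countable. They cover $A_n(\pi)$ up to a null set, for otherwise II could choose $D_{n+1}$ inside the remainder, and I's reply would enlarge the family. Let $\Pi_{n+1}$ be the union of these families over $\pi\in\Pi_n$.

Define $\alpha_n=y_n(\pi)$ on $A_n(\pi)$, $\pi\in\Pi_n$, and $\alpha_n=0$ elsewhere. On $A_n(\pi)$ we have $\alpha_{n+1}=h_n(\pi)$ a.s., so \eqref{eq:E} gives $\E_n(\alpha_{n+1})\ge\alpha_n$.

Outside a locally null set, each $\omega$ lies in $A_n(\pi_n)$ for exactly one $\pi_n\in\Pi_n$, for every $n$. By disjointness $\pi_{n+1}$ extends $\pi_n$. These positions form a play won by I, in which $y_n=\alpha_n(\omega)$ and $x_n=I_{B_n}(\omega)$. Hence $\limsup_n\alpha_n(\omega)\le Q(\omega)$.

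\medskip\noindent\emph{Step 2: A winning strategy for II yields $(\beta_n)$, with $\beta_0\le y+\delta$, for any $\delta>0$.}
The strategy never produces $y_{n+1}=0$, since I could then win by always choosing $h=0$.

Put $\delta_n=2^{-n}\delta$. We construct countable sets $\Pi_n$ of pairs $(\pi,S)$. Here $\pi$ is a position at the start of round $n$ consistent with the strategy, $S\in\G_n$ is a subset of $D_n(\pi)$, and the events $S$ occurring in $\Pi_n$ are disjoint. We then define
\[
\beta_n=(y_n(\pi)+\delta_n)\wedge1\ \text{ on }S,\quad(\pi,S)\in\Pi_n,\qquad\beta_n=1\ \text{ elsewhere}.
\]
Let $\Pi_0$ consist of the initial position, paired with $\Omega$.

Fix $(\pi,S)\in\Pi_n$ and an integer $m\ge1/\delta_{n+1}$. For $1\le k\le m$, consider all moves of I at $\pi$ to which II's reply has $y_{n+1}\le k/m$. Select countably many of the resulting positions, such that the union $R_k$ of their events $D_{n+1}$ contains the event of every such reply up to a null set. Put
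\[
j(\omega)=\min\{k:\omega\in R_k\},\qquad h=(j-1)/m,
\]
with $j=m+1$ if $\omega$ is in none of the $R_k$. We claim that
\begin{equation}\label{eq:claim}
\E_n(h)<y_n(\pi)\qquad\text{a.s.\ on }D_n(\pi).
\end{equation}
If not, I can play $h$, together with the subset of $D_n(\pi)$ on which \eqref{eq:claim} fails. Player II replies with a nonnull event on which $h=k/m$, for some $k\ge1$. Up to a null set this event lies in $R_k$, where $h\le(k-1)/m$. This contradiction proves the claim.

For $k\le m$, split $S\cap\{j=k\}$ into countably many disjoint events $S'\in\G_{n+1}$, each contained in $D_{n+1}(\pi')$ for one of the positions $\pi'$ selected for $R_k$. Place the pairs $(\pi',S')$ in $\Pi_{n+1}$. On $S$ we then have
\[
\beta_{n+1}\le h+1/m+\delta_{n+1}\le h+\delta_n .
\]
Together with \eqref{eq:E}, \eqref{eq:claim} and $\beta_{n+1}\le1$, this gives $\E_n(\beta_{n+1})\le\beta_n$.

Now fix $\omega$. If at some stage it belongs to none of the events $S$, then $\beta_n(\omega)=1$ from that stage on. Otherwise it determines a play won by II, in which $y_n\le\beta_n(\omega)$ and $x_n=I_{B_n}(\omega)$. In both cases $\limsup_n\beta_n(\omega)\ge Q(\omega)$.

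\medskip\noindent\emph{Step 3: Conclusion.}
Player I wins $\Gamma(0)$. Let $y^*$ be the supremum of those $y$ for which I has a winning strategy. Step 1 gives $(\alpha_n)$ with $\alpha_0\ge y^*-\varepsilon/3$. If $y^*+\varepsilon/3>1$, take $\beta_n\equiv1$. Otherwise II has a winning strategy in $\Gamma(y^*+\varepsilon/3)$, by Theorem \ref{thm:det}, and we apply Step 2 with $\delta=\varepsilon/3$.
\end{proof}

\begin{remark}
Determinacy cannot be avoided here. On the binary tree, let $\E_n$ be alternately the maximum and the minimum over the two successors, and let $Q$ be an indicator. If $\alpha_0>0$ the maximizer wins by never letting $\alpha$ decrease, and if $\beta_0<1$ the minimizer wins by never letting $\beta$ increase. Thus Theorem \ref{thm:disc} implies Borel determinacy for binary games, which is not provable in Zermelo set theory \cite{Friedman}.
\end{remark}

\section{Existence of solutions: The general problem}

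We return to the setting of Section 3.

\begin{theorem}\label{thm:main}
Let $F$ be a balanced driver and $Q$ a bounded $\F$-measurable function. Then the BSDE with data $(F,Q)$ has a unique solution $Y$. Moreover:
\begin{enumerate}
\item[(i)] there are lower solutions $U^k$ and upper solutions $V^k$ such that $U^k_\sigma\to Y_\sigma$ and $V^k_\sigma\to Y_\sigma$ in probability, for every $n$ and every stopping time $\sigma\le T_n$; in particular, \eqref{eq:nogap} holds;
\item[(ii)] $\lim_{t\uparrow T}Y_t=Q$ q.s.\ on $\{C_T<\infty\}$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $a>0$ the driver $a^{-1}F(t,az)$ is again balanced. After an affine change we may therefore assume $0\le Q\le1$.

\medskip\noindent\emph{Step 1: Lower and upper solutions with close initial values.}
For $X\in L^\infty(\F_{T_{n+1}})$ put $\E_n(X)=Y^X_{T_n}$, using Lemma \ref{lem:finite}. These maps preserve constants. By Lemma \ref{lem:lin}, $\E_n(X)-\E_n(X')=E_{\tilde\PP}[X-X'|\F_{T_n}]$ for some $\tilde\PP\in\fP$, so \eqref{eq:E} holds. Take $(\alpha_n)$ and $(\beta_n)$ from Theorem \ref{thm:disc}, with $\G_n=\F_{T_n}$ and $\varepsilon=1/k$.

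Start a process at $\alpha_0$, and give it on each $]T_n,T_{n+1}]$ the increments of $Y^{\alpha_{n+1}}$. Its total increment over that interval is
\[
\alpha_{n+1}-\E_n(\alpha_{n+1})\le\alpha_{n+1}-\alpha_n,
\]
so its value at $T_n$ is at most $\alpha_n$. Let $U^k$ be this process, stopped at the first $T_n$ at which it is nonpositive. Since $F$ does not depend on $Y$ and vanishes at $z=0$, $U^k$ satisfies \eqref{eq:bsde}. Since $0\le Y^{\alpha_{n+1}}\le1$, we have $-1\le U^k\le2$. Whether or not it is stopped, $\limsup_nU^k_{T_n}\le Q$ outside a locally null set. By Lemma \ref{lem:sample}, $U^k$ is a lower solution.

In the same way, start at $\beta_0$, use the increments of $Y^{\beta_{n+1}}$, and stop at the first $T_n$ at which the value is at least one. This gives an upper solution $V^k$, with $-1\le V^k\le2$ and $V^k_0-U^k_0\le1/k$.

\medskip\noindent\emph{Step 2: Existence and uniqueness.}
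By Lemma \ref{lem:lin}, $V^k-U^k$ is a nonnegative martingale under some $\PP^k\in\fP$. For $\sigma\le T_n$ and $\delta>0$, we get $\PP^k(V^k_\sigma-U^k_\sigma>\delta)\le1/(k\delta)$. Lemma \ref{lem:equiv}(i), applied on $[0,T_n]$ with $K=n\kappa$, then shows that
\begin{equation}\label{eq:gap}
V^k_\sigma-U^k_\sigma\to0\qquad\text{in }\PP\text{-probability}.
\end{equation}
Any solution lies between $U^k$ and $V^k$ and is right continuous, so there is at most one.

Put $X_n=\sup_kU^k_{T_n}$. Lower solutions lie below upper solutions, so $U^k_{T_n}\le X_n\le V^k_{T_n}$ for every $k$. By the martingale property in Lemma \ref{lem:lin}, $U^k\le Y^{X_n}\le V^k$ on $[0,T_n]$. By \eqref{eq:gap}, for $\sigma\le T_n$,
\[
Y^{X_n}_\sigma=\lim_kU^k_\sigma=\lim_kV^k_\sigma .
\]
The processes $Y^{X_n}$, restricted to $[0,T_n]$, are therefore consistent and define an $F$-martingale $Y$. A lower solution lies below every $V^k$, and hence below $Y$. Similarly, an upper solution lies above $Y$. Thus $Y$ is a solution and (i) holds.

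\medskip\noindent\emph{Step 3: The terminal value where the clock is finite.}
Both $Q$ and $\overline Y$ lie q.s.\ between $\overline{U^k}$ and $\overline{V^k}$, and $E_{\PP^k}[\overline{V^k}-\overline{U^k}]\le1/k$. Hence the event $\{|\overline Y-Q|>\delta,\ C_T\le K\}$ has $\PP^k$-probability tending to zero. By Lemma \ref{lem:equiv}(ii), it is null under every member of $\fP$. Finally, $Y$ converges almost surely under some member of $\fP$. By Lemma \ref{lem:equiv}(ii) again, it converges q.s.\ on $\{C_T<\infty\}$. This proves (ii).
\end{proof}

\begin{remark}\label{rem:all}
An $F$-martingale $Y$ is both a lower and an upper solution for $Q=\overline Y$, and so is the solution for this terminal value. The theorem therefore accounts for every bounded process satisfying \eqref{eq:bsde}. If $C_T<\infty$ $\PP$-a.s., part (ii) gives a solution in the classical sense, with no moment condition on $C_T$. If $C_T$ is bounded, all members of $\fP$ are equivalent and Definition \ref{def:sol} reduces to the classical one.
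\end{remark}

\section{Comparison of solutions}

\begin{theorem}[Comparison theorem]\label{thm:comp}
Let $Y$ and $Y'$ be the solutions for data $(F,Q)$ and $(F',Q')$, as in Theorem \ref{thm:main}. Let $\sigma\le T_n$ be a stopping time and let $\eta$ be bounded and $\F_\sigma$-measurable. If $F\ge F'$ and $Q\ge Q'+\eta$ q.s., then $Y_\sigma\ge Y'_\sigma+\eta$ a.s.
\end{theorem}

\begin{proof}
Let $V$ be an upper solution for $(F,Q)$ and $U$ a lower solution for $(F',Q')$. Then $\overline V-\overline U\ge\eta$ q.s., so $V_\sigma-U_\sigma\ge\eta$ by Lemma \ref{lem:lin}. Pass to the limit using Theorem \ref{thm:main}(i).
\end{proof}

\begin{remark}
The comparison need not be strict. In Remark \ref{rem:ex}, the terminal values $I_{\{W_t/t\to1\}}$ and $1$ both have solution $Y\equiv1$.
\end{remark}

\section{Nonlinear expectations and their applications}

\subsection{The extension to all measurable claims}

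For a balanced driver $F$, write $\E(Q|\F_\sigma)=Y_\sigma$, where $Y$ is the solution for $(F,Q)$.

\begin{theorem}
For bounded measurable $Q,Q'$ and stopping times $\sigma\le\tau\le T_n$:
\begin{enumerate}
\item[(1)] if $Q\ge Q'$ q.s., then $\E(Q|\F_\sigma)\ge\E(Q'|\F_\sigma)$;
\item[(2)] $\E(0|\F_\sigma)=0$, and $\E(Q+\eta|\F_\sigma)=\E(Q|\F_\sigma)+\eta$ for bounded $\F_\sigma$-measurable $\eta$;
\item[(3)] $\E(\E(Q|\F_\tau)|\F_\sigma)=\E(Q|\F_\sigma)$;
\item[(4)] $\E(I_AQ|\F_\sigma)=I_A\E(Q|\F_\sigma)$ for $A\in\F_\sigma$.
\end{enumerate}
Furthermore, $\E(\cdot|\F_0)$ is the only functional on the bounded measurable functions which satisfies (1) and maps $\overline Y$ to $Y_0$ for every $F$-martingale $Y$.
\end{theorem}

\begin{proof}
Properties (1) and (2) follow from Theorem \ref{thm:comp}. So does (4), because $|I_AQ-Q|\le I_{A^c}\sup|Q|$ and $|I_AQ|\le I_A\sup|Q|$. For (3), apply Remark \ref{rem:all} to the $F$-martingale $Y_{\cdot\wedge\tau}$. The last statement follows from \eqref{eq:nogap}.
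\end{proof}

\subsection{Games with measurable payoffs}

Let $W$ be the coordinate process on $C([0,\infty[;\R^d)$ under Wiener measure, and let $\mathbb A,\mathbb B$ be compact metric spaces. Let $\theta(\omega,t,a,b)\in\R^d$ be bounded, predictable in $(\omega,t)$ and continuous in $(a,b)$. Predictable controls $a,b$, with values in $\mathbb A,\mathbb B$, determine by Girsanov's theorem a law $\PP^{a,b}$ under which $W-\int\theta(t,a_t,b_t)\,dt$ is a Brownian motion.

\begin{theorem}\label{thm:sdg}
Suppose that Isaacs' condition holds, that is,
\[
F(t,z):=\max_{a\in\mathbb A}\min_{b\in\mathbb B}z\cdot\theta(t,a,b)=\min_{b\in\mathbb B}\max_{a\in\mathbb A}z\cdot\theta(t,a,b).
\]
Then for every bounded Borel function $Q$ of the path,
\[
\sup_a\inf_bE_{\PP^{a,b}}[Q]=\inf_b\sup_aE_{\PP^{a,b}}[Q]=\E(Q|\F_0).
\]
\end{theorem}

\begin{proof}
Take $M=W$, $\mu_t=t$, $T_n=n$ and $c=\sup|\theta|^2$. Then $F$ is balanced and each $\PP^{a,b}$ lies in $\fP$. Let $U$ be a lower solution, with integrand $Z$. By measurable selection there is a control $a$ attaining the outer maximum in $F(t,Z_t)$. For any $b$, the drift of $U$ under $\PP^{a,b}$ is $Z_t\cdot\theta(t,a_t,b_t)-F(t,Z_t)\ge0$. So $U$ is a bounded submartingale, and $U_0\le E_{\PP^{a,b}}[\overline U]\le E_{\PP^{a,b}}[Q]$. Likewise, an upper solution $V$ yields a control $b$ with $E_{\PP^{a,b}}[Q]\le V_0$ for all $a$. The result follows from \eqref{eq:nogap}.
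\end{proof}

Now let $\mathbb A,\mathbb B$ be finite and let $\mathbb S$ be any measurable space. After a history $h\in(\mathbb A\times\mathbb B\times\mathbb S)^n$, two players choose actions $a,b$ simultaneously, and a state is drawn from a probability kernel $q_n(\cdot|h,a,b)$. A strategy is a sequence of measurable maps from histories to mixed actions. By the Ionescu Tulcea theorem, each pair of strategies defines a law on $\Omega=(\mathbb A\times\mathbb B\times\mathbb S)^{\mathbb N}$.

\begin{theorem}\label{thm:sg}
For every bounded product-measurable payoff $Q$ on $\Omega$, this zero-sum game has a value.
\end{theorem}

\begin{proof}
Assume $0\le Q\le1$. Let $\G_n$ be generated by the first $n$ stages, and let $\PP$ be the law when both players randomize uniformly. Every law of play is absolutely continuous with respect to $\PP$ on each $\G_n$, so it does not charge locally null sets. Let $\E_n(X)(h)$ be the value of the matrix game with entries $\int X(h,a,b,s)\,q_n(ds|h,a,b)$. These maps preserve constants and satisfy \eqref{eq:E}, so Theorem \ref{thm:disc} applies.

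Optimal mixed actions can be chosen as Borel functions of the matrix. If the maximizer uses them with $X=\alpha_{n+1}$, then $\alpha$ is a bounded submartingale against every opposing strategy, and the expected payoff is at least $\alpha_0$. In the same way the minimizer can hold it to at most $\beta_0\le\alpha_0+\varepsilon$.
\end{proof}

\subsection{$p$-harmonic measure}

Let $1<p<\infty$, let $G\subset\R^d$ be a bounded domain, and put $\mathbf a(\xi)=|\xi|^{p-2}\xi$. A function is \emph{$p$-harmonic} if it is a continuous weak solution in $W^{1,p}_{\rm loc}(G)$ of $\operatorname{div}\mathbf a(\nabla u)=0$. We assume that $G$ is \emph{regular}, meaning that each $g\in C(\partial G)$ has a $p$-harmonic extension $Hg\in C(\overline G)$. This is so for Lipschitz domains, and for all bounded domains when $p>d$.

For bounded $f$ on $\partial G$, the lower Perron solution $\underline Hf$ is the supremum of the $p$-subharmonic functions $u$, bounded above, with $\limsup_{x\to z}u(x)\le f(z)$ for all $z\in\partial G$. The upper solution is $\overline Hf=-\underline H(-f)$, and $\overline HI_E$ is the \emph{$p$-harmonic measure} of $E$. We use the following facts from \cite[Chapters 3, 6 and 9]{HKM}. We have $\underline Hf\le\overline Hf$. The map $H$ is monotone and preserves constants. A uniformly bounded sequence of $p$-harmonic functions has a subsequence converging locally uniformly to a $p$-harmonic function.

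\begin{theorem}\label{thm:pharm}
For every Borel set $E\subseteq\partial G$,
\[
\underline HI_E=\overline HI_E=\sup\{\overline HI_K:K\subseteq E\text{ compact}\}.
\]
In particular, the $p$-harmonic measures of $E$ and $\partial G\setminus E$ sum to one.
\end{theorem}

For $p\ne2$, finitely many sets of $p$-harmonic measure zero can cover the boundary of a half-plane \cite{LMW}, so the usual arguments of measure theory are unavailable. We shall instead approximate $g\mapsto Hg(x)$, uniformly in $g$, by a nonlinear expectation on a finitely branching tree. This requires two lemmas. The point of the first is that no bound on the energy of $u$ or $v$ is assumed.

\begin{lemma}\label{lem:loc}
Let $u,v:G\to[0,1]$ be $p$-harmonic and let $\psi\in W^{1,p}(G)$. Suppose that $u-v\le\psi$ a.e.\ outside a compact subset of $G$. Then, for $0<\theta\le1$,
\[
\|\nabla(u-v-\psi-\theta)^+\|_{L^p}\le k(p,\theta)\,\|\nabla\psi\|_{L^p}.
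\]
\end{lemma}

\begin{proof}
We write $k$ for constants depending only on $p$. Put $w=u-v-\psi$, $b=\int|\nabla\psi|^p$, $q=\max(p,2)$ and
\[
J(t)=\int_{\{w>t\}}(|\nabla u|+|\nabla v|)^p,\qquad t\ge0.
\]
Then $J(t)\le J(0)<\infty$, as $w^+$ has compact support. Testing both equations with $(w-t)^+$ and using H\"older's inequality gives
\[
\int_{\{w>t\}}(\mathbf a(\nabla u)-\mathbf a(\nabla v))\cdot(\nabla u-\nabla v)
=\int_{\{w>t\}}(\mathbf a(\nabla u)-\mathbf a(\nabla v))\cdot\nabla\psi\le2J(t)^{1-1/p}b^{1/p}.
\]
The integrand on the left is at least $k^{-1}(|\nabla u|+|\nabla v|)^{p-q}|\nabla u-\nabla v|^q$. A second use of H\"older's inequality yields $\int_{\{w>t\}}|\nabla u-\nabla v|^p\le kJ(t)^{1-1/q}b^{1/q}$, and so
\begin{equation}\label{eq:w}
\int_{\{w>t\}}|\nabla w|^p\le k\big(J(t)^{1-1/q}b^{1/q}+b\big).
\end{equation}

For $0\le t<s\le1$ let $\eta=\min\{1,(w-t)^+/(s-t)\}$. Testing the equation for $u$ with $\eta^pu$ gives the Caccioppoli inequality $\int\eta^p|\nabla u|^p\le p^p\int|\nabla\eta|^p$, and the same holds for $v$. By \eqref{eq:w} and Young's inequality,
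\[
J(s)\le k(s-t)^{-p}\big(J(t)^{1-1/q}b^{1/q}+b\big)\le\tfrac12J(t)+k(s-t)^{-pq}b.
\]
Iterate this along the levels $\theta\lambda^i$, $i\ge0$, where $\lambda^{-pq}=3/2$. Since $J$ is bounded and $\sum_i(3/4)^i<\infty$, we obtain $J(\theta)\le k\theta^{-pq}b$. Now apply \eqref{eq:w} with $t=\theta$.
\end{proof}

Let $\mathcal C$ be the set of continuous functions from $\partial G$ to $[0,1]$.

\begin{lemma}\label{lem:dec}
For $x\in G$ and $0<\varepsilon\le1$ there are finitely many pairs $(x_i,\chi_i)\in G\times\mathcal C$, each $\chi_i$ having support of diameter at most $\varepsilon$, such that for all $g,g'\in\mathcal C$,
\[
Hg(x)-Hg'(x)\le\max_i\big\{H(g\wedge\chi_i)(x_i)-H(g'\wedge\chi_i)(x_i)\big\}+\varepsilon .
\]
\end{lemma}

\begin{proof}
Choose finitely many Lipschitz functions $\chi_j:\R^d\to[0,1]$, with supports of diameter at most $\varepsilon$ and $\max_j\chi_j=1$ on $\overline G$. Let $(y_l)$ be dense in $G$. Suppose that, for every $m$, the family of all pairs $(y_l,\chi_j)$ with $l\le m$ fails for some $g_m,g'_m$. Let $r_m\in[-1,1]$ be the corresponding maximum. Along a subsequence $r_m\to r$, and $Hg_m$, $Hg'_m$ and $H(g_m\wedge\chi_j)$ converge locally uniformly to $p$-harmonic functions $u$, $u'$ and $u_j$. Since $H(g'_m\wedge\chi_j)\le Hg'_m$,
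\begin{equation}\label{eq:contra}
u_j\le u'+r\ \text{ on }G\text{ for all }j,\qquad u(x)\ge u'(x)+r+\varepsilon .
\end{equation}

Put $\theta=\varepsilon/4$. On $\partial G$ we have $g_m-g_m\wedge\chi_j\le1-\chi_j$. By continuity up to the boundary, Lemma \ref{lem:loc} applies to $Hg_m$ and $H(g_m\wedge\chi_j)$ with $\psi=1-\chi_j+\theta$. Its bound does not depend on $m$, so by weak compactness
\[
\Psi_j:=(u-u_j-1+\chi_j-2\theta)^+\in W^{1,p}_0(G).
\]
Let $\Psi=\sum_j\Psi_j$. At each point of $G$ some $\chi_j$ equals one, so \eqref{eq:contra} gives $u-u'\le r+2\theta+\Psi$.

Take $\varphi_l\in C_c^\infty(G)$ converging to $\Psi$ in $W^{1,p}(G)$, and apply Lemma \ref{lem:loc} to $u$ and $u'$ with $\psi_l=r+2\theta+\Psi-\varphi_l$. As $\nabla\psi_l\to0$ in $L^p$, Poincar\'e's inequality shows that $(u-u'-\psi_l-\theta)^+\to0$ in $L^p$. Hence $u-u'\le r+3\theta$ on $G$, which contradicts \eqref{eq:contra}.
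\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pharm}]
Fix $x\in G$ and $0<\delta<1$, and put $\varepsilon_n=2^{-n-1}\delta$.

\medskip\noindent\emph{Step 1: A nonlinear expectation on a tree.}
We build a tree whose nodes $s$ carry labels $(x_s,\chi_s)\in G\times\mathcal C$. The root has label $(x,1)$. At a node $s$ of depth $n$, apply Lemma \ref{lem:dec} to $x_s$ and $\varepsilon_n$, and give $s$ one child $si$, with label $(x_i,\chi_s\wedge\chi_i)$, for each resulting pair. Put $\Phi_s(g)=H(g\wedge\chi_s)(x_s)$. For a vector $h=(h_i)$ indexed by the children of $s$, define
\[
m^0_s(h)=\inf_{g'\in\mathcal C}\Big[\Phi_s(g')+\max_i\big(h_i-\Phi_{si}(g')\big)\Big],\qquad m_s(h)=m^0_s(h)-m^0_s(0).
\]
If $h_i=\Phi_{si}(g)$, then Lemma \ref{lem:dec} and the choice $g'=g$ give $\Phi_s(g)-\varepsilon_n\le m_s^0(h)\le\Phi_s(g)$. Using this also with $g=0$, we get
\begin{equation}\label{eq:approx}
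\big|m_s\big((\Phi_{si}(g))_i\big)-\Phi_s(g)\big|\le\varepsilon_n\qquad\text{for all }g\in\mathcal C.
\end{equation}
Moreover $m_s$ preserves constants, and
\begin{equation}\label{eq:max}
m_s(h)-m_s(h')\le\max_i(h_i-h'_i).
\end{equation}

Let $\Omega$ be the compact space of branches $(s_n)$, with its natural filtration, and let $\PP$ choose children uniformly. The only locally null set is the empty set, and the $m_s$ define maps $\E_n$ satisfying \eqref{eq:E}. Let $\Omega'$ be the closed set of branches along which no $\chi_{s_n}$ vanishes identically. Along such a branch the supports of $\chi_{s_n}$ shrink to a point $z\in\partial G$, which depends continuously on the branch. Define
\[
Q=\limsup_n\Phi_{s_n}(1)\ \text{ on }\Omega'\cap\{z\in E\},\qquad Q=0\ \text{ elsewhere},
\]
and take $(\alpha_n)$ and $(\beta_n)$ from Theorem \ref{thm:disc}, with $\beta_0\le\alpha_0+\delta$.

\medskip\noindent\emph{Step 2: Two compact sets.}
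The branches with $\alpha_n\ge\delta$ for all $n$ form a compact set, on which $Q>0$. Its image under $z$ is a compact set $K\subseteq E$. The branches with $\beta_n\le\Phi_{s_n}(1)-\delta$ for all $n$ also form a compact set. It lies in $\Omega'$, since $\beta_n\ge0$, and on it $Q<\limsup_n\Phi_{s_n}(1)$. Its image is therefore a compact set $K'\subseteq\partial G\setminus E$. We claim that, for $g\in\mathcal C$,
\begin{equation}\label{eq:two}
Hg(x)\ge\alpha_0-2\delta\ \text{ if }g=1\text{ near }K,\qquad
Hg(x)\le\beta_0+2\delta\ \text{ if }g=0\text{ near }K'.
\end{equation}

Suppose the first inequality fails. By \eqref{eq:approx} and \eqref{eq:max}, each node of depth $n$ has a child at which $\alpha-\Phi(g)$ has decreased by at most $\varepsilon_n$. So there is a branch with $\alpha_n\ge\Phi_{s_n}(g)+\delta$ for all $n$. On this branch $z\in K$, and hence $\Phi_{s_n}(g)=\Phi_{s_n}(1)$ for large $n$. Thus $\limsup_n\alpha_n\ge Q+\delta$, a contradiction.

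If the second inequality fails, we find in the same way a branch with $\Phi_{s_n}(g)\ge\beta_n+\delta$ for all $n$. On this branch $z\in K'$, so $\Phi_{s_n}(g)=0$ for large $n$. This contradicts $\beta_n\ge0$.

\medskip\noindent\emph{Step 3: The Perron solutions.}
Choose $g_j\in\mathcal C$ decreasing to $I_K$, each equal to one near $K$. Then $u=\lim_jHg_j$ is $p$-harmonic, and its upper limits at the boundary are at most $\inf_jg_j=I_K$. By \eqref{eq:two}, $\underline HI_K(x)\ge u(x)\ge\alpha_0-2\delta$. Functions increasing to $1-I_{K'}$ give, in the same way, $\overline HI_E(x)\le\beta_0+2\delta$. Therefore
\[
\overline HI_E(x)\le\underline HI_K(x)+5\delta .
\]
Both $\underline HI_E$ and $\overline HI_K$ lie between $\underline HI_K$ and $\overline HI_E$. As $\delta$ and $x$ were arbitrary, the stated equalities follow. The last assertion holds because $\overline HI_{\partial G\setminus E}=1-\underline HI_E$.
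\end{proof}

\section{Conclusions}

We have shown that a balanced BSDE in a general space remains well posed, in Perron's sense, when its clock is allowed to run to infinity. Every bounded measurable terminal value determines one solution, solutions can be compared, and the associated nonlinear expectation has a canonical extension to all bounded measurable claims. Borel determinacy takes over the role played by contraction when the clock is bounded, and by duality when the driver is convex. The same principle gives values for stochastic games with general payoffs, and the resolutivity of Borel sets for the $p$-Laplacian.

Our results concern scalar equations, bounded terminal values and drivers which do not depend on $Y$. We have also assumed that the jumps of the clock are bounded, and that the jumps of the linearizing martingales stay away from $-1$. Theorem \ref{thm:pharm} is a statement about sets, and we make no claim that all bounded Borel functions are resolutive.

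\begin{thebibliography}{99}\small

\bibitem{BG} Borkar, V. S. and Ghosh, M. K. (1992). Stochastic differential games: Occupation measure based approach. \emph{J. Optim. Theory Appl.} \textbf{73} 359--385.

\bibitem{BC} Briand, P. and Confortola, F. (2008). BSDEs with stochastic Lipschitz condition and quadratic PDEs in Hilbert spaces. \emph{Stochastic Process. Appl.} \textbf{118} 818--838.

\bibitem{BH} Briand, P. and Hu, Y. (1998). Stability of BSDEs with random terminal time and homogenization of semilinear elliptic PDEs. \emph{J. Funct. Anal.} \textbf{155} 455--494.

\bibitem{CW} Chen, Z. and Wang, B. (2000). Infinite time interval BSDEs and the convergence of $g$-martingales. \emph{J. Austral. Math. Soc. Ser. A} \textbf{69} 187--211.

\bibitem{Cohen} Cohen, S. N. (2012). Representing filtration consistent nonlinear expectations as $g$-expectations in general probability spaces. \emph{Stochastic Process. Appl.} \textbf{122} 1601--1626.

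\bibitem{CE} Cohen, S. N. and Elliott, R. J. (2012). Existence, uniqueness and comparisons for BSDEs in general spaces. \emph{Ann. Probab.} \textbf{40} 2264--2297.

\bibitem{DV} Davis, M. H. A. and Varaiya, P. (1974). The multiplicity of an increasing family of $\sigma$-fields. \emph{Ann. Probab.} \textbf{2} 958--963.

\bibitem{DKN} Denk, R., Kupper, M. and Nendel, M. (2018). Kolmogorov-type and general extension results for nonlinear expectations. \emph{Banach J. Math. Anal.} \textbf{12} 515--540.

\bibitem{EH} El Karoui, N. and Huang, S.-J. (1997). A general result of existence and uniqueness of backward stochastic differential equations. In \emph{Backward Stochastic Differential Equations}. Pitman Res. Notes Math. Ser. \textbf{364} 27--36. Longman, Harlow.

\bibitem{Elliott} Elliott, R. J. (1976). The existence of value in stochastic differential games. \emph{SIAM J. Control Optim.} \textbf{14} 85--94.

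\bibitem{Follmer} F\"ollmer, H. (1972). The exit measure of a supermartingale. \emph{Z. Wahrsch. Verw. Gebiete} \textbf{21} 154--166.

\bibitem{Friedman} Friedman, H. M. (1971). Higher set theory and mathematical practice. \emph{Ann. Math. Logic} \textbf{2} 325--357.

\bibitem{FHT} Fuhrman, M., Hu, Y. and Tessitore, G. (2009). Ergodic BSDEs and optimal ergodic control in Banach spaces. \emph{SIAM J. Control Optim.} \textbf{48} 1542--1566.

\bibitem{HL} Hamad\`ene, S. and Lepeltier, J.-P. (1995). Zero-sum stochastic differential games and backward equations. \emph{Systems Control Lett.} \textbf{24} 259--263.

\bibitem{HKM} Heinonen, J., Kilpel\"ainen, T. and Martio, O. (1993). \emph{Nonlinear Potential Theory of Degenerate Elliptic Equations}. Oxford Univ. Press, Oxford.

\bibitem{JS} Jacod, J. and Shiryaev, A. N. (2003). \emph{Limit Theorems for Stochastic Processes}, 2nd ed. Springer, Berlin.

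\bibitem{Kechris} Kechris, A. S. (1995). \emph{Classical Descriptive Set Theory}. Springer, New York.

\bibitem{LMW} Llorente, J. G., Manfredi, J. J. and Wu, J.-M. (2005). $p$-harmonic measure is not additive on null sets. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)} \textbf{4} 357--373.

\bibitem{MS93} Maitra, A. and Sudderth, W. (1993). Borel stochastic games with lim sup payoff. \emph{Ann. Probab.} \textbf{21} 861--885.

\bibitem{MS98} Maitra, A. and Sudderth, W. (1998). Finitely additive stochastic games with Borel measurable payoffs. \emph{Internat. J. Game Theory} \textbf{27} 257--267.

\bibitem{Martin85} Martin, D. A. (1985). A purely inductive proof of Borel determinacy. In \emph{Recursion Theory}. Proc. Sympos. Pure Math. \textbf{42} 303--308. Amer. Math. Soc., Providence, RI.

\bibitem{Martin98} Martin, D. A. (1998). The determinacy of Blackwell games. \emph{J. Symbolic Logic} \textbf{63} 1565--1581.

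\bibitem{NN} Najnudel, J. and Nikeghbali, A. (2011). A new kind of augmentation of filtrations. \emph{ESAIM Probab. Stat.} \textbf{15} S39--S57.

\bibitem{NvH} Nutz, M. and van Handel, R. (2013). Constructing sublinear expectations on path space. \emph{Stochastic Process. Appl.} \textbf{123} 3100--3121.

\bibitem{PPS} Papapantoleon, A., Possama\"{\i}, D. and Saplaouras, A. (2018). Existence and uniqueness results for BSDEs with jumps: The whole nine yards. \emph{Electron. J. Probab.} \textbf{23}. arXiv:1607.04214.

\bibitem{PR} Possama\"{\i}, D. and Rodrigues, M. (2024). Reflections on BSDEs. \emph{Electron. J. Probab.} \textbf{29}.

\bibitem{Royer} Royer, M. (2006). Backward stochastic differential equations with jumps and related non-linear expectations. \emph{Stochastic Process. Appl.} \textbf{116} 1358--1376.

\end{thebibliography}

\end{document}
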